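\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\sP}{\mathsf P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\bc}{\beta_{\mathrm c}}

\begin{document}

\title[Maximum of the hierarchical DG model]{A limit law for the maximum of the hierarchical DG model at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the integer-valued Gaussian (DG) model on the hierarchical lattice of branching number $b\ge2$ and depth $n$. For every inverse temperature $\beta>0$ we find a centering $m_n$ such that, whenever the fractional part of $m_n$ converges, the centered maximum tends in law to a randomly shifted discrete Gumbel variable and the extremal process to a decorated Poisson process. Biskup and Huang proved this for $\beta<\bc:=2\pi^2/\log b$. At $\bc$, the usual coefficient $3/2$ of the logarithmic term in $m_n$ increases by an explicit positive constant. Above $\bc$, the leading term is determined by a transfer operator attached to a non-trivial fixed point of the renormalization group. We prove that the renormalization group flow converges to that fixed point exponentially fast for all $\beta>\bc$.
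\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
The extremes of a branching random walk are by now well understood. After centering, the maximum converges to a randomly shifted Gumbel law (A\"id\'ekon~\cite{Aid}; Bramson, Ding and Zeitouni~\cite{BDZ}), and the near-maximal values form a decorated Poisson process (Madaule~\cite{Mad}). These results go back to the work of Bramson~\cite{Bra} and Lalley and Sellke~\cite{LS} on branching Brownian motion. They apply to the hierarchical Gaussian Free Field (GFF), which is a branching random walk with normal steps.

Conditioning the hierarchical GFF to take integer values produces the hierarchical \emph{DG model}, which has a phase transition at $\bc:=2\pi^2/\log b$. For $\beta<\bc$, Biskup and Huang~\cite{BH1} coupled the DG model to the GFF and deduced limit laws for its maximum and extremal process. In~\cite{BH2} they computed the covariance and the fractional-charge correlations for $\beta\le\bc$ and for $\beta-\bc$ small and positive. A non-trivial renormalization fixed point in the latter regime had been found earlier by Marchetti and Perez~\cite{MP} and Benfatto and Renn~\cite{BR}. The behavior of the maximum at and above $\bc$ is posed as an open problem in~\cite{BH2}.

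There are two obstacles. First, convergence of the renormalization group flow, with a rate, was known only up to slightly above $\bc$. Second, for $\beta\ge\bc$ the coupling to the GFF fails. One faces a branching Markov chain whose steps depend periodically on the position and also on time, and at $\bc$ the time dependence is not summable. The closest results concern time-homogeneous branching diffusions in a periodic medium (Hamel, Nolen, Roquejoffre and Ryzhik~\cite{HNRR}; Lubetzky, Thornett and Zeitouni~\cite{LTZ}) and the local time of a random walk on a tree (Biskup and Louidor~\cite{BL}). Derivative martingales for branching Markov additive processes with finitely many types are studied by Liang, Ren, Shi and Yang~\cite{LRSY}. None of these covers the chain at hand.

\subsection{Overview}
We prove the limit laws of~\cite{BH1} for all $\beta>0$, with a centering that depends on the phase. To remove the first obstacle we show that the renormalization map is a strict contraction on a class of log-concave sequences of Fourier coefficients. No small parameter is involved. To remove the second we give up the comparison with the GFF and study directly the nonlinear recursion satisfied by the Laplace functional of the field. This argument treats the three regimes together.

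\section{Main results}

\subsection{The model and convergence of the maximum}
Fix $b\ge2$ and $\beta>0$, and let $\Lambda_n:=\{0,\dots,b-1\}^n$. We view $\Lambda_n$ as the $n$-th generation of the $b$-ary tree with root $\varrho$. For $x,y\in\Lambda_n$, let $n-d(x,y)$ be the generation of their last common ancestor. The hierarchical Laplacian $\Delta_n$ of~\cite{BH1} is the matrix with $(-\Delta_n)^{-1}(x,y)=n+1-d(x,y)$. The DG model is the probability measure
\[
P_{n,\beta}(\varphi)\propto e^{\frac12\beta(\varphi,\Delta_n\varphi)},\qquad\varphi\in\Z^{\Lambda_n}.
\]

The centering requires some notation. Let $g$ be the density of $\mathcal N(0,1/\beta)$ and define $1$-periodic functions by
\[
u_0(z):=\sum_{j\in\Z}g(z-j),\qquad u_k:=\frac{g*u_{k-1}^b}{\int_0^1u_{k-1}^b}.
\]
Theorem~\ref{T:flow} below shows that $u_k$ converges to a positive function $u_\infty$. For $1\le k\le\infty$ consider the Markov transition densities on $\R$,
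\begin{equation}\label{E:Q}
Q_k(z,z'):=\frac{g(z'-z)\,u_{k-1}(z')^b}{(g*u_{k-1}^b)(z)}.
\end{equation}
For $\zeta\in\R$, let $e^{\psi(\zeta)}$ be the principal eigenvalue of the operator
\[
\phi\mapsto\int Q_\infty(\cdot,z')\,e^{\zeta(z'-\,\cdot)}\phi(z')\,\dd z'
\]
on continuous $1$-periodic functions. By Lemma~\ref{L:eig} there are unique $\lambda,v>0$ with
\begin{equation}\label{E:lambda}
v=\psi'(\lambda)\quad\text{and}\quad\lambda v=\psi(\lambda)+\log b.
\end{equation}
Set $\kappa:=0$ when $\beta\ne\bc$, and
\begin{equation}\label{E:kappa}
\kappa:=\frac{4b(b^2+b+1)}{(b+1)^2}\,\frac{\sin^2(\log b)}{(b-1)^2+4b\sin^2(\log b)}\qquad\text{when }\beta=\bc.
\end{equation}
The centering is
\begin{equation}\label{E:mn}
m_n:=vn-\frac1\lambda\Bigl(\frac32+\kappa\Bigr)\log n.
\end{equation}
We call a sequence $n_k\to\infty$ an \emph{$s$-sequence} if $m_{n_k}-\lfloor m_{n_k}\rfloor\to s\in[0,1]$.

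\begin{theorem}[Limit law of the maximum]\label{T:max}
For every $b\ge2$ and $\beta>0$ there are a constant $\hat c_\beta\in(0,\infty)$ and a random variable $\mathcal Z_\beta$, a.s.\ positive and finite, such that along every $s$-sequence
\[
P_{n_k,\beta}\Bigl(\max_{x\in\Lambda_{n_k}}\varphi_x\le\lfloor m_{n_k}\rfloor+r\Bigr)\longrightarrow E\Bigl(\exp\bigl\{-\hat c_\beta\,e^{\lambda(s-r)}\mathcal Z_\beta\bigr\}\Bigr),\qquad r\in\Z.
\]
In particular, $\max_{x\in\Lambda_n}\varphi_x-m_n$ is tight.
\end{theorem}

For $\beta\le\bc$ we have $u_\infty=1$ and $\psi(\zeta)=\zeta^2/(2\beta)$, so $\lambda=\sqrt{2\beta\log b}$ and $v=\sqrt{2\log b/\beta}$. Below $\bc$ we thus recover \cite[Theorem~2.1]{BH1}. At $\bc$,
\[
m_n=\frac{\log b}\pi\,n-\frac1{2\pi}\Bigl(\frac32+\kappa\Bigr)\log n.
\]

\subsection{Extremal process}
Write $[x]_n:=\sum_{i=1}^nx_ib^{-i}$ and
\[
\eta_n:=\sum_{x\in\Lambda_n}\delta_{[x]_n}\otimes\delta_{\varphi_x-\lfloor m_n\rfloor}.
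\]
Point measures carry the vague topology. For a point measure $\omega$ on $\Z$, let $\max\omega$ be the supremum of its support.

\begin{theorem}[Limit extremal process]\label{T:proc}
For every $b\ge2$ and $\beta>0$ there are a constant $\tilde c_\beta\in(0,\infty)$, a random Borel measure $Z_\beta$ on $[0,1]$, and a law $\nu_\beta$ on locally finite point measures on $\Z$ such that, along every $s$-sequence,
\[
\eta_{n_k}\overset{\rm law}\longrightarrow\sum_{i\ge1}\delta_{x_i}\otimes\omega_i(\cdot-r_i).
\]
Here, given $Z_\beta$, the points $(x_i,r_i,\omega_i)$ form a Poisson process with intensity
\[
\tilde c_\beta\,e^{\lambda s}\,Z_\beta\otimes\Bigl(\sum_{r\in\Z}e^{-\lambda r}\delta_r\Bigr)\otimes\nu_\beta.
\]
Almost surely, $Z_\beta$ is finite, has no atoms and charges every non-empty open set. For $\nu_\beta$-almost every $\omega$ we have $\max\omega=0$ and $\omega(\Z)=\infty$. In Theorem~\ref{T:max} one can take $\mathcal Z_\beta=Z_\beta([0,1])$ and $\hat c_\beta=\tilde c_\beta/(e^\lambda-1)$.
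\end{theorem}

That the clusters are infinite was conjectured in~\cite{BH1}, and is new also for $\beta<\bc$.

\subsection{Discussion}
The measure $Z_\beta$ is a derivative-martingale limit for the branching chain with kernel $Q_\infty$. For $\beta\le\bc$ this chain is the GFF. At $\bc$ the random shift is therefore still that of the GFF, but the maximum lies lower than the GFF maximum by $\frac\kappa{2\pi}\log n+O(1)$. A change in the $\log n$ term was anticipated in~\cite{BH1,BH2}. Since $e^\pi$ is transcendental, $\log b\notin\pi\Z$, and so $\kappa>0$ for every $b$. For $b=2$ it is about $0.60$.

For $\beta>\bc$, it was suggested in \cite[Section~2.3]{BH1} that the limit law keeps its form, and that the centering and the tail exponent follow from the subcritical ones on replacing $1/\beta$ by the variance per generation. Theorem~\ref{T:max} confirms the first part. The second part is false in general, because $v$ depends on $\psi$ near $\lambda$ while the variance depends on $\psi$ near $0$.

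\begin{proposition}\label{P:speed}
Let $\beta>\bc$ and $v_0:=\sqrt{2\log b/\beta}$.
\begin{enumerate}
\item For $x\in\Lambda_n$ we have $\operatorname{Var}(\varphi_x)=\psi''(0)\,n+O(1)$, and $0<\psi''(0)<1/\beta$.
\item We have $v\le v_0$, with equality if and only if $v_0$ is an integer. In that case also $\lambda=\sqrt{2\beta\log b}$.
\end{enumerate}
\end{proposition}

If $b\ge24$, then $\beta:=2\log b$ exceeds $\bc$ and $v_0=1$. At this temperature $m_n$ is exactly the GFF centering, although the variance per generation is strictly smaller than that of the GFF.

\subsection{Outline}
Section~\ref{S:inputs} states the two results on which everything else rests. The first is proved in Section~\ref{S:flow}. Section~\ref{S:transfer} develops the linear theory needed for the second, which is proved in Section~\ref{S:tail}. The limit laws are derived in Section~\ref{S:limit}. Constants $c,C\in(0,\infty)$ may depend on $b$ and $\beta$ and may change from line to line.

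\section{Two main inputs}\label{S:inputs}

\subsection{Representation as a tree-indexed Markov chain}
Complete \eqref{E:Q} by the kernel $Q_0(z,\{j\}):=g(j-z)/u_0(z)$, $j\in\Z$. Let $\mathbb P^z_n$ be the law of the following process on the first $n$ generations of the tree. The root value $\varphi_\varrho$ has law $Q_n(z,\cdot)$. Given generation $j-1$, the values in generation $j$ are independent, and a vertex whose parent has value $z'$ receives a sample from $Q_{n-j}(z',\cdot)$.

We use one result of~\cite{BH1}, namely Lemma~3.2 there, in which $e^{-v_k}$ is a multiple of our $u_k$. It states that, for every $\beta>0$, \emph{the law of $\{\varphi_x\colon x\in\Lambda_n\}$ under $\mathbb P_n^0$ is $P_{n,\beta}$}. Note that all the kernels commute with integer shifts.

\subsection{Control of the flow}
The first input describes the functions $u_k$.

\begin{theorem}[Renormalization group flow]\label{T:flow}
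The functions $u_k$ are bounded above and away from zero, uniformly in $k$, and converge uniformly to an even function $u_\infty$. Moreover:
\begin{enumerate}
\item If $\beta\ne\bc$, then $\|u_k-u_\infty\|_\infty\le Ce^{-ck}$.
\item If $\beta\le\bc$, then $u_\infty=1$. If $\beta>\bc$, all Fourier coefficients of $u_\infty$ are positive.
\item If $\beta=\bc$, then $\|u_{k+1}-u_k\|_\infty\le Ck^{-3/2}$ and $u_k(z)=1+2\epsilon_k\cos(2\pi z)+O(1/k)$, where $\epsilon_k>0$ and
\[
\epsilon_k^2=\frac1{\mathfrak a k}+O\Bigl(\frac{\log k}{k^2}\Bigr),\qquad\mathfrak a:=\frac{(b-1)(b+1)^3}{b^2+b+1}.
\]
\end{enumerate}
\end{theorem}

The new part is the full range $\beta>\bc$. The flow for $\beta\le\bc$ was analyzed in~\cite{BH1,BH2}; we include a short proof to have the estimates in the form needed here.

\subsection{Tail of the Laplace functional}
Let $\FF$ be the set of functions $f\colon\Z\to[0,\infty]$ that vanish on some left half-line. Put $\Phi(t):=1-(1-t)^b$ and
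\[
U_n^f(z):=1-\mathbb E_n^z\Bigl(\exp\Bigl\{-\sum_{x\in\Lambda_n}f(\varphi_x)\Bigr\}\Bigr),\qquad F_n^f:=\Phi(U_{n-1}^f).
\]
By the branching property, $F_n^f(z)$ is the quantity defining $U_n^f$ computed conditionally on $\varphi_\varrho=z$. Hence
\begin{equation}\label{E:rec}
U_n=Q_n\Phi(U_{n-1}).
\end{equation}
Let $h$ be the positive eigenfunction corresponding to $e^{\psi(\lambda)}$, with $\int_0^1h=1$, and set
\[
y_n(z):=-z-m_n.
\]

\begin{theorem}[Tail asymptotics]\label{T:tail}
For each $f\in\FF$ there are $\CC(f),C_f\in[0,\infty)$ such that, for all $R>0$,
\[
\limsup_{n\to\infty}\ \sup_{z\colon0\le y_n(z)\le R}\Bigl|\frac{e^{\lambda y_n(z)}}{h(z)}F_n^f(z)-\CC(f)\,y_n(z)\Bigr|\le C_f.
\]
Moreover, $\CC(f(\cdot+1))=e^\lambda\CC(f)$, and $\CC(f)>0$ unless $f$ vanishes identically.
\end{theorem}

Equation \eqref{E:rec} is a discrete Fisher--KPP equation. We exploit the idea, due in this form to~\cite{HNRR} and Nolen, Roquejoffre and Ryzhik~\cite{NRR}, that on the diffusive scale the nonlinearity acts as a Dirichlet boundary condition. We implement it with exact solutions of the adjoint linear equation in place of sub- and supersolutions.

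\section{Renormalization group flow}\label{S:flow}

Let $\theta:=e^{-2\pi^2/\beta}$, so that $\bc$ corresponds to $b\theta=1$. Write $u_k(z)=\sum_qa_k(q)e^{2\pi\ii qz}$ and $\epsilon_k:=a_k(1)$. For a sequence $a$ we denote its convolution powers by $A:=a^{*b}$ and $B:=a^{*(b-1)}$. Then $a_0(q)=\theta^{q^2}$ and
\[
a_{k+1}=\mathcal Ra_k,\qquad\text{where}\quad\mathcal Ra(q):=\theta^{q^2}A(q)/A(0).
\]
Convolution preserves log-concavity of positive sequences. It also preserves strict log-concavity, by the Cauchy--Binet formula. By induction, $\theta^{-q^2}a_k(q)$ is positive, even, log-concave and equal to one at $q=0$. In particular,
\begin{equation}\label{E:apriori}
a_k(q)\le\theta^{q^2}\quad\text{and}\quad a_k(q+1)\le\epsilon_ka_k(q),\qquad q\ge0.
\end{equation}
Each $u_k$ is an average of translates of $u_0$, so $\min u_0\le u_k\le\max u_0$.

\subsection{Subcritical and critical regimes}
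The upper bound in the next lemma streamlines an argument from \cite[Section~4]{BH1}.

\begin{lemma}\label{L:eps}
For all $\beta>0$ and $k\ge0$,
\[
\frac{b\theta\epsilon_k}{1+C\epsilon_k^2}\le\epsilon_{k+1}\le b\theta\epsilon_k(1-c\epsilon_k^2).
\]
\end{lemma}

\begin{proof}
We drop the index $k$. By \eqref{E:apriori}, $a(q)\le\epsilon^{|q|}$ and $\epsilon\le\theta<1$, so $1\le A(0)\le1+C\epsilon^2$. Together with $A(1)\ge b\epsilon$ this gives the lower bound. Every $b$-tuple of integers with sum one has a positive entry, so
\[
A(1)\le b\sum_{\ell\ge1}a(\ell)B(1-\ell)\le b\epsilon\sum_{\ell\ge0}a(\ell)B(-\ell)\le b\epsilon\bigl[A(0)-a(-1)B(1)\bigr].
\]
As $B(1)\ge\epsilon$, the upper bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:flow} for $\beta\le\bc$]
We have $\|u_k-1\|_\infty\le C\epsilon_k$, and Lemma~\ref{L:eps} settles the case $b\theta<1$. Let $b\theta=1$. The lemma gives $\epsilon_{k+1}^{-2}\ge\epsilon_k^{-2}+2c$, so $\epsilon_k^2=O(1/k)$. Put $d_k:=a_k(2)/\epsilon_k^2\le1$. Sorting $b$-tuples by $\sum_i|\ell_i|$ and dropping the index,
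\begin{align*}
A(0)&=1+b(b-1)\epsilon^2+O(\epsilon^4),\\
A(1)&=b\epsilon+\bigl[b(b-1)d+3\tbinom b3\bigr]\epsilon^3+O(\epsilon^5),\\
A(2)&=\bigl[bd+\tbinom b2\bigr]\epsilon^2+O(\epsilon^4).
\end{align*}
Therefore
\[
\epsilon_{k+1}=\epsilon_k\Bigl[1-(b-1)\Bigl(\frac{b+2}2-d_k\Bigr)\epsilon_k^2+O(\epsilon_k^4)\Bigr],\qquad d_{k+1}=b^{-3}d_k+b^{-4}\tbinom b2+O(1/k).
\]
The second recursion gives $d_k=d_\star+O(1/k)$ with $d_\star:=1/[2(b^2+b+1)]$. Since $(b-1)(b+2-2d_\star)=\mathfrak a$, the first gives $\epsilon_{k+1}^{-2}=\epsilon_k^{-2}+\mathfrak a+O(1/k)$. This proves the asymptotics of $\epsilon_k$. Finally,
\[
u_k(z)=1+2\epsilon_k\cos(2\pi z)+2d_\star\epsilon_k^2\cos(4\pi z)+O(k^{-3/2})
\]
and $\epsilon_{k+1}-\epsilon_k=O(k^{-3/2})$, which yields the remaining claims.
\end{proof}

\subsection{Supercritical regime}
Let $b\theta>1$. By Lemma~\ref{L:eps}, $\epsilon_{k+1}\ge c\epsilon_k$ always, and $\epsilon_{k+1}\ge\epsilon_k$ when $\epsilon_k$ is below a fixed threshold. Hence $\inf_k\epsilon_k>0$. Since $a_{k+1}(q+1)\ge c\,\theta^{(q+1)^2}a_k(q)\epsilon_k$, induction on $q$ gives
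\[
\underline a(q):=\inf_{k\ge0}a_k(q)>0,\qquad q\in\Z.
\]
Let $\KK$ be the set of even sequences $a\ge\underline a$ such that $a(0)=1$ and $\theta^{-q^2}a(q)$ is log-concave. This set contains every $a_k$. Its members are bounded by $\theta^{q^2}$, it is compact under pointwise convergence, and it is closed under weighted geometric means.

For $a\in\KK$ and $q\in\Z$, let $X_q$ be a random variable with
\[
P(X_q=\ell)=\frac{a(\ell)B(q-\ell)}{A(q)},\qquad\text{and set}\quad p(q,\ell):=b\bigl[P(X_{q+1}>\ell)-P(X_q>\ell)\bigr].
\]
The positivity of $p$ is a case of Efron's monotonicity theorem~\cite{Efr}.

\begin{lemma}\label{L:kernel}
The numbers $p(q,\ell)$ are strictly positive and continuous in $a\in\KK$. There is $C_0\ge1$ such that, for all $a\in\KK$ and $q\ge0$,
\[
\sum_\ell p(q,\ell)=1\quad\text{and}\quad\sum_\ell|\ell|\,p(q,\ell)\le\frac q2+C_0.
\]
\end{lemma}

\begin{proof}
As $B$ is strictly log-concave, $P(X_{q+1}=\ell)/P(X_q=\ell)$ is strictly increasing in $\ell$. This gives positivity. Continuity follows by dominated convergence. The variable $X_q$ is a coordinate of an exchangeable $b$-tuple with sum $q$. So $EX_q=q/b$ and $\sum_\ell p(q,\ell)=b(EX_{q+1}-EX_q)=1$.

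The ratio $P(X_q=\ell+1)/P(X_q=\ell)$ is multiplied by at most $\theta^2$ when $\ell$ increases by one. If $\ell_*$ is a mode of $X_q$, it follows that $P(X_q=\ell_*\pm j)\le\theta^{j(j-1)}$. Hence $\operatorname{Var}X_q\le C$ uniformly in $a$ and $q$. Use $p(q,\ell)\le bP(X_{q+1}>\ell)$ for $\ell\ge q/b$, and $p(q,\ell)\le bP(X_q\le\ell)$ for $\ell<q/b$. This gives $\sum_\ell|\ell-q/b|\,p(q,\ell)\le C$.
\end{proof}

We will see that $p$ is the derivative of $\mathcal R$ acting on discrete gradients. The gradient of an even function changes sign at $-1/2$, and the resulting cancellation produces a contraction. The weighted norm is chosen as in the proof of Harris' theorem by Hairer and Mattingly~\cite{HM}. For even $\phi\colon\Z\to\R$ write $\nabla\phi(q):=\phi(q+1)-\phi(q)$ and
\[
\|\phi\|_\eta:=\sup_{q\ge0}\frac{|\nabla\phi(q)|}{1+\eta q}.
\]

\begin{proposition}\label{P:contr}
There are $\eta>0$ and $\gamma<1$ such that, for all $a,a'\in\KK$,
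\[
\bigl\|\log(\mathcal Ra'/\mathcal Ra)\bigr\|_\eta\le\gamma\,\bigl\|\log(a'/a)\bigr\|_\eta.
\]
\end{proposition}

\begin{proof}
Let $\alpha>0$ be the infimum of $\min\{p(q,0),p(q,-1)\}$ over $a\in\KK$ and $0\le q\le4C_0$. It is positive by compactness. Put $\eta:=\alpha/C_0$.

Suppose $\phi:=\log(a'/a)$ has finite norm, and let $a^t:=ae^{t\phi}\in\KK$ for $t\in[0,1]$. Use a superscript $t$ for the associated objects. As $\phi$ grows at most quadratically, we may differentiate termwise to get $\frac{\dd}{\dd t}\log A^t(q)=b\,E\phi(X^t_q)$. Summation by parts gives
\[
\frac{\dd}{\dd t}\nabla\log A^t(q)=\sum_\ell p^t(q,\ell)\,\nabla\phi(\ell).
\]
We have $\nabla\phi(-1-\ell)=-\nabla\phi(\ell)$. So $|\nabla\phi(\ell)|\le(1+\eta|\ell|)\|\phi\|_\eta$ for all $\ell$, and the terms $\ell=0$ and $\ell=-1$ have opposite signs. By Lemma~\ref{L:kernel}, for $q\ge0$ the sum is at most
\[
\bigl[1+\eta(q/2+C_0)-2\alpha1_{\{q\le4C_0\}}\bigr]\|\phi\|_\eta
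\]
in absolute value. For $q\le4C_0$ the bracket equals $1-\alpha+\eta q/2$. For $q>4C_0$ it is at most $1+\frac34\eta q$. In both cases it is at most $\gamma(1+\eta q)$, with one constant $\gamma<1$. Now integrate over $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:flow} for $\beta>\bc$]
Completing the square shows that $a_0^{*b}(q)$ is $\theta^{q^2/b}$ times a positive $b$-periodic function of $q$. So $\|\log(a_1/a_0)\|_\eta<\infty$. Proposition~\ref{P:contr} and $a_k(0)=1$ yield $|\log a_{k+1}(q)-\log a_k(q)|\le C\gamma^kq^2$. With \eqref{E:apriori},
\[
\|u_{k+1}-u_k\|_\infty\le C\gamma^k\sum_qq^2\theta^{q^2}.
\]
The Fourier coefficients of the limit are at least $\underline a(q)>0$.
\end{proof}

\section{Transfer operators}\label{S:transfer}

\subsection{Principal eigenvalues}
By Theorem~\ref{T:flow}, uniformly in $1\le k\le\infty$,
\begin{equation}\label{E:gauss}
c\,g(z'-z)\le Q_k(z,z')\le C\,g(z'-z).
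\end{equation}
For $\zeta\in\mathbb C$, let $L_{k,\zeta}$ be the operator on $C(\R/\Z)$ with kernel
\[
L_{k,\zeta}(z,z'):=\sum_{j\in\Z}Q_k(z,z'+j)\,e^{\zeta(z'+j-z)}.
\]
Theorem~\ref{T:flow} gives, for all $\beta$ and locally uniformly in $\zeta$,
\begin{equation}\label{E:BV}
\sup_{z,z'}|L_{k,\zeta}-L_{\infty,\zeta}|\le Ck^{-1/2},\qquad\sup_{z,z'}|L_{k+1,\zeta}-L_{k,\zeta}|\le Ck^{-3/2}.
\end{equation}
For real $\zeta$ and $z,z'\in[0,1]$, the terms $j=0,1$ of the sum are bounded below and the whole sum is bounded above. Hence, with $c=c(\zeta)$ and for all $1\le k\le\infty$,
\begin{equation}\label{E:aper}
|L_{k,\zeta+\ii\xi}(z,z')|\le(1-c\xi^2)\,L_{k,\zeta}(z,z'),\qquad\xi\in[-\pi,\pi].
\end{equation}

Fix $\zeta_0\in\R$. The kernel $L_{\infty,\zeta_0}$ is continuous and strictly positive. By the Perron--Frobenius (Jentzsch) theorem, its principal eigenvalue is simple, strictly dominates the rest of the spectrum, and has positive left and right eigenfunctions. Analytic perturbation theory \cite[Chapter~VII]{Kato} provides a closed disc $\D$ centered at $\zeta_0$ and $\vartheta<1$ with the following properties. The eigenvalue $e^{\psi(\zeta)}$ and its right and left eigenfunctions $h_\zeta,\tilde h_\zeta$, normalized by $\int_0^1h_\zeta=\int_0^1h_\zeta\tilde h_\zeta=1$, extend analytically to a neighborhood of $\D$. On $\D$ we have $\operatorname{Re}h_\zeta,\operatorname{Re}\tilde h_\zeta\ge c$ and
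\begin{equation}\label{E:gap}
e^{-\ell\psi(\zeta)}L_{\infty,\zeta}^\ell(z,z')=h_\zeta(z)\tilde h_\zeta(z')+O(\vartheta^\ell),\qquad\ell\ge1.
\end{equation}
For $k$ beyond some $k_0$, the operator $L_{k,\zeta}$ has a simple eigenvalue $e^{\psi_k(\zeta)}$ near $e^{\psi(\zeta)}$. This eigenvalue and its spectral projection are Lipschitz functions of the operator. We shrink $\D$ and increase $k_0$ whenever convenient.

\begin{lemma}\label{L:eig}
On $\R$, the function $\psi$ is even, $\psi(0)=0$, $\psi''>0$, and $\psi(\zeta)-\zeta^2/(2\beta)$ is $\beta$-periodic. Consequently \eqref{E:lambda} has a unique positive solution. Moreover, uniformly on $\D$,
\begin{equation}\label{E:psik}
\psi_k(\zeta)=\psi(\zeta)-\frac{\kappa(\zeta)}k+O(k^{-3/2}),
\end{equation}
where $\kappa(\cdot)$ is analytic, is real on $\R$, vanishes identically if $\beta\ne\bc$, and satisfies $\kappa(\lambda)=\kappa$.
\end{lemma}

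\begin{proof}
Evenness of $\psi$ follows from that of $u_\infty$, and $L_{\infty,0}1=1$ gives $\psi(0)=0$. By \eqref{E:aper}, $\operatorname{Re}\psi(\zeta+\ii\xi)\le\psi(\zeta)-c\xi^2$ for small $\xi$, so $\psi''>0$.

Let $\GG_\zeta$ be the operator multiplying $e^{2\pi\ii qz}$ by $\theta^{q^2}e^{2\pi\ii q\zeta/\beta}$. Conjugation by the function $g*u_{k-1}^b$ turns $L_{k,\zeta}$ into
\begin{equation}\label{E:conj}
e^{\zeta^2/(2\beta)}\,\GG_\zeta J_k,\qquad\text{where}\quad J_k:=\frac{u_{k-1}^b}{g*u_{k-1}^b}
\end{equation}
acts by multiplication. This shows the periodicity. Thus $\zeta\psi'(\zeta)-\psi(\zeta)$ increases strictly from $0$ to $\infty$ on $[0,\infty)$, which determines $\lambda$.

For $\beta\ne\bc$, \eqref{E:psik} follows from Theorem~\ref{T:flow}(1). Let $\beta=\bc$ and write $J_k=\bar J_k(1+j_k)$, with $\bar J_k$ constant and $\int_0^1j_k=0$. Since $b\theta=1$, Theorem~\ref{T:flow}(3) gives
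\[
j_k(z)=2(b-1)\epsilon_{k-1}\cos(2\pi z)+O(1/k).
\]
The principal eigenvalue of $\GG_\zeta$ is $1$, with constant left and right eigenfunctions. By second-order perturbation theory, that of $\GG_\zeta(1+j_k)$ equals
\[
1+\int_0^1j_k\,(1-\GG_\zeta)^{-1}\GG_\zeta j_k+O(\|j_k\|_\infty^3)=1+(b-1)^2\epsilon_{k-1}^2\Theta(\zeta)+O(k^{-3/2}),
\]
where the inverse is taken on mean-zero functions and $\Theta(\zeta):=\sum_\pm(be^{\pm2\pi\ii\zeta/\beta}-1)^{-1}$. The same expansion holds at $\zeta=0$, where $\psi_k(0)=0$. Subtracting the logarithms eliminates $\bar J_k$ and gives \eqref{E:psik} with
\[
\kappa(\zeta)=\frac{(b-1)^2}{\mathfrak a}\bigl[\Theta(0)-\Theta(\zeta)\bigr]=\frac{4b(b^2+b+1)}{(b+1)^2}\,\frac{\sin^2(\pi\zeta/\beta)}{(b-1)^2+4b\sin^2(\pi\zeta/\beta)}.
\]
At $\bc$ we have $\lambda=2\pi$ and $\pi\lambda/\beta=\log b$, which gives \eqref{E:kappa}.
\end{proof}

The same function appears in~\cite{BH2} at imaginary arguments: $-2\kappa(2\pi\ii\alpha)$ is the exponent $\tau(\alpha)$ of the logarithmic correction to the critical fractional charge found there.

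\subsection{Products}
For $n>k$ set
\[
K_{n,k,\zeta}:=L_{n,\zeta}\cdots L_{k+1,\zeta},\qquad S_k(\zeta):=k\psi(\zeta)-\kappa(\zeta)\log k.
\]
The next statement is a discrete Levinson-type theorem; compare Benzaid and Lutz~\cite{BeLu}.

\begin{proposition}\label{P:prod}
Uniformly in $\zeta\in\D$, $n>k\ge k_0$ and $z,z'$,
\[
e^{S_k(\zeta)-S_n(\zeta)}K_{n,k,\zeta}(z,z')=e^{-(n-k)\psi(\zeta)}L_{\infty,\zeta}^{n-k}(z,z')+O(k^{-1/2}).
\]
\end{proposition}

\begin{proof}
We suppress $\zeta$. Let $\Pi_j$ and $\Pi$ be the spectral projections of $L_j$ and $L_\infty$ corresponding to $e^{\psi_j}$ and $e^\psi$. Write $e^{-\psi}L_\infty=\Pi+N$, and put $R_j:=\Pi_j\Pi+(1-\Pi_j)(1-\Pi)$. Then $\Pi_jR_j=R_j\Pi$ and, by \eqref{E:BV},
\[
R_j=1+O(j^{-1/2}),\qquad R_j^{-1}R_{j-1}=1+O(j^{-3/2}).
\]
So $R_j^{-1}e^{-\psi_j}L_jR_j=\Pi+N_j$, with $\Pi N_j=N_j\Pi=0$ and $N_j=N+O(j^{-1/2})$.

By \eqref{E:gap}, there is a norm, equivalent to the supremum norm uniformly in $\zeta$, in which $N$ and all $N_j$ with $j\ge k_0$ have operator norm at most some $\vartheta'<1$. Hence, for $n>k\ge k_0$,
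\[
(\Pi+N_n)\cdots(\Pi+N_{k+1})=\Pi+N_n\cdots N_{k+1}=(\Pi+N)^{n-k}+O(k^{-1/2}),
\]
and these products are uniformly bounded. Now
\[
e^{-\sum_{j=k+1}^n\psi_j}K_{n,k}=R_n(\Pi+N_n)(R_n^{-1}R_{n-1})(\Pi+N_{n-1})\cdots(\Pi+N_{k+1})R_{k+1}^{-1}.
\]
Expand in the differences $R_j^{-1}R_{j-1}-1$. The terms containing at least one of them have total norm at most $C[\exp(C\sum_{j>k}j^{-3/2})-1]=O(k^{-1/2})$. By \eqref{E:psik}, $\sum_{j=k+1}^n\psi_j=S_n-S_k+O(k^{-1/2})$. This proves the claim in operator norm. For the kernels, apply the estimate for $K_{n,k+1}$ to the function $L_{k+1}(\cdot,z')$ and use \eqref{E:BV}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:speed}]
Take $\zeta_0=0$. We have $E_{n,\beta}e^{\zeta\varphi_x}=(K_{n,k_0,\zeta}\phi_\zeta)(0)$, where $\phi_\zeta(z)$ is the $\mathbb P^z_{k_0}$-expectation of $e^{\zeta(\varphi_{x'}-z)}$ for a leaf $x'$. By Proposition~\ref{P:prod}, $e^{-n\psi(\zeta)}E_{n,\beta}e^{\zeta\varphi_x}$ is analytic and bounded on $\D$, uniformly in $n$, and it equals one at $\zeta=0$. Cauchy's estimates give the formula for the variance.

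Let $\zeta$ be real and $\psi_{\rm per}(\zeta):=\psi(\zeta)-\zeta^2/(2\beta)$. By \eqref{E:conj}, $e^{\psi_{\rm per}(\zeta)}$ is an eigenvalue of $\mathcal A_\zeta:=J_\infty^{1/2}\GG_\zeta J_\infty^{1/2}$, with a positive $L^2$-normalized eigenfunction $e_\zeta$. Let $c_\zeta(q)$ be the Fourier coefficients of $J_\infty^{1/2}e_\zeta$, which is a multiple of $u_\infty^bh_\zeta$. Then
\[
e^{\psi_{\rm per}(\zeta)}=\sum_q\theta^{q^2}\cos(2\pi q\zeta/\beta)|c_\zeta(q)|^2\le\langle e_\zeta,\mathcal A_0e_\zeta\rangle-2\theta\bigl[1-\cos(2\pi\zeta/\beta)\bigr]|c_\zeta(1)|^2.
\]
The operator $\mathcal A_0$ is self-adjoint with simple top eigenvalue $1$. Also $c_0(1)>0$, by Theorem~\ref{T:flow}(2) and $h_0=1$. Letting $\zeta\to0$ gives $\psi_{\rm per}''(0)<0$. We also see that $\psi_{\rm per}\le0$. Equality at $\zeta$ forces $e_\zeta=e_0$ and then $\zeta\in\beta\Z$. Conversely, $\psi_{\rm per}$ and $\psi_{\rm per}'$ vanish on $\beta\Z$.

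By convexity, $v=\min_{\zeta>0}[\log b+\psi(\zeta)]/\zeta$. Taking $\zeta=\beta v_0$ gives $v\le v_0$, with strict inequality unless $v_0\in\Z$. If $v_0\in\Z$, then $\lambda=\beta v_0$ and $v=v_0$ solve \eqref{E:lambda}.
\end{proof}

From now on $\zeta_0=\lambda$ and $\varsigma^2:=\psi''(\lambda)$. Note that $h=h_\lambda$.

\begin{lemma}\label{L:exact}
There are $T\ge3$ and continuous $1$-periodic functions $H_{k,\zeta},G_{k,\zeta}$, for $k\ge T$ and $\zeta\in\D$, with the following properties. They are analytic in $\zeta$, real for real $\zeta$, uniformly bounded, and have real parts at least $c$. As $k\to\infty$ they converge uniformly to $h_\zeta$ and $\tilde h_\zeta$, respectively. The functions
\[
\fh_{k,\zeta}(z):=e^{\zeta z+S_k(\zeta)}H_{k,\zeta}(z),\qquad\fl_{k,\zeta}(z):=e^{-\zeta z-S_k(\zeta)}G_{k,\zeta}(z)
\]
satisfy, for $k>T$,
\begin{equation}\label{E:exact}
Q_k\fh_{k-1,\zeta}=\fh_{k,\zeta},\qquad\int_\R\fl_{k,\zeta}(z)Q_k(z,\cdot)\,\dd z=\fl_{k-1,\zeta}.
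\end{equation}
\end{lemma}

\begin{proof}
Put $\bar H_n:=e^{S_T-S_n}K_{n,T}h_\zeta$, with $\bar H_T:=h_\zeta$. By Proposition~\ref{P:prod} and \eqref{E:gap}, $\bar H_n=h_\zeta+O(T^{-1/2})$ and
\[
\bar H_n=h_\zeta\int_0^1\tilde h_\zeta\bar H_k+O(k^{-1/2}+\vartheta^{n-k}),\qquad n>k\ge T.
\]
So $\bar H_n$ converges uniformly to $\alpha(\zeta)h_\zeta$, with $\alpha$ analytic and $\alpha=1+O(T^{-1/2})$. Take $T$ large and $H_n:=\bar H_n/\alpha$.

Similarly, $e^{S_j-S_n}\int_0^1\tilde h_\zeta(z)K_{n,j}(z,\cdot)\,\dd z=\tilde h_\zeta+O(j^{-1/2})$ uniformly in $n>j$. Composing with the bounded kernel $e^{S_k-S_j}K_{j,k}$ shows that
\[
G_k:=\lim_{n\to\infty}e^{S_k-S_n}\int_0^1\tilde h_\zeta(z)K_{n,k}(z,\cdot)\,\dd z
\]
exists uniformly. It equals $\tilde h_\zeta+O(k^{-1/2})$. The relations \eqref{E:exact} hold by construction.
\end{proof}

\subsection{The tilted chain}
We omit the index $\zeta$ when $\zeta=\lambda$. Define
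\[
\sP_k(z,z'):=\frac{\fh_{k-1}(z')}{\fh_k(z)}Q_k(z,z'),\qquad\pi_k:=\fl_k\fh_k=G_kH_k.
\]
By \eqref{E:exact} and \eqref{E:gauss}, $\sP_k$ is a Markov density comparable to $g(z'-z-\lambda/\beta)$. Also $c\le\pi_k\le C$. Let $\sP_{n,k}:=\sP_n\cdots\sP_{k+1}$, and let $\mathfrak n$ be the density of $\mathcal N(0,\varsigma^2)$. The following local limit theorem is proved by the usual spectral method.

\begin{lemma}\label{L:llt}
For $n>k\ge T$ we have $\sP_{n,k}(z,z')\le C(n-k)^{-1/2}$. For fixed $\delta\in(0,1/2]$, with $\ell:=\lfloor\delta n\rfloor$ and $k:=n-\ell$,
\[
\sup_{z,z'}\Bigl|\sqrt\ell\,\sP_{n,k}(z,z')-\pi_k(z')\,\mathfrak n\Bigl(\frac{y_k(z')-y_n(z)}{\sqrt\ell}\Bigr)\Bigr|\underset{n\to\infty}\longrightarrow0.
\]
\end{lemma}

\begin{proof}
Inversion of the Fourier series defining the kernels gives
\[
\sP_{n,k}(z,z')=\frac1{2\pi}\int_{-\pi}^\pi e^{-\ii\xi(z'-z)}\,e^{S_k(\lambda)-S_n(\lambda)}K_{n,k,\lambda+\ii\xi}(z,z')\frac{H_k(z')}{H_n(z)}\,\dd\xi.
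\]
By \eqref{E:aper} and Proposition~\ref{P:prod}, the integrand is at most $C(1-c\xi^2)^{n-k}$ in modulus. This proves the first claim. For $\xi=t/\sqrt\ell$ with $t$ fixed, Proposition~\ref{P:prod}, \eqref{E:gap} and $m_n-m_k=v\ell+O(1)$ show that the integrand equals
\[
\exp\Bigl\{\ii t\,\frac{y_k(z')-y_n(z)}{\sqrt\ell}-\frac{\varsigma^2t^2}2\Bigr\}\pi_k(z')+o(1),
\]
uniformly in $z,z'$. Dominated convergence gives the second claim.
\end{proof}

We also need ballot estimates that use only a martingale structure.

\begin{lemma}\label{L:ballot}
Let $Y_0=y\ge0,Y_1,\dots,Y_\ell$ be an adapted process and let $C_1<\infty$. Assume:
\begin{enumerate}
\item[(i)] the conditional density of $Y_{j+1}-Y_j$ lies between $C_1^{-1}g(\cdot-e_j)$ and $C_1g(\cdot-e_j)$, for constants $|e_j|\le C_1$;
\item[(ii)] there is a martingale $N_j$ with $|N_j-Y_j|\le C_1$.
\end{enumerate}
Let $\tau:=\inf\{j\colon Y_j<0\}$. Then, with constants independent of $y$ and $\ell$,
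\begin{enumerate}
\item $E(e^{|Y_\tau|};\tau\le\ell)\le C$ and $|E(Y_\ell;\tau>\ell)-y|\le C$;
\item $\sum_{j\le\ell}E(e^{-aY_j};\tau>j)\le C_a$ for each $a>0$;
\item $P(\tau>\ell)\le C(1+y)/\sqrt\ell$;
\item $E(Y_\ell^2;\tau>\ell)\le C(1+y)(1+y+\sqrt\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition a normal variable with variance $1/\beta$ and mean at least $-C_1$ to be negative. Its absolute value is then stochastically largest when the mean is $-C_1$. So (i) gives $E(e^{|Y_{j+1}|};\tau=j+1)\le CP(\tau=j+1)$. Summing over $j$ and applying optional stopping to $N$ yields (1).

Let $a\in(0,1]$. The increment of $N$ is centered and is below $-1$ with conditional probability at least $c$. Hence the conditional mean of $e^{-aN_{j+1}}$ is at least $(1+ca^2)e^{-aN_j}$, and so
\[
ca^2\sum_{j<\ell}E(e^{-aN_j};\tau>j)\le E\bigl(e^{-aN_{\tau\wedge\ell}}-1\bigr)+E\bigl(1-e^{-aN_0}\bigr).
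\]
As $e^{at}-1\le a(e^t-1)$, part (1) bounds the first term by $Ca$. The second is at most $\min\{1,a(y+C_1)\}$. Thus
\begin{equation}\label{E:green}
\sum_{j<\ell}E(e^{-aY_j};\tau>j)\le Ca^{-2}\min\{1,a(1+y)\},
\end{equation}
which implies (2). For $j<\ell$,
\[
P(\tau>\ell)\le e\,E(e^{-aY_j};\tau>j)+a\,E(Y_j;\tau>j).
\]
Average over $j$, take $a=\ell^{-1/2}$, and use (1) and \eqref{E:green} to get (3). Finally, $EN_{\tau\wedge\ell}^2\le EN_0^2+CE(\tau\wedge\ell)$, and so (3) implies (4).
\end{proof}

For $n\ge2T$ and $z\in\R$, let $X_0:=z$, sample $X_j$ from $\sP_{n-j+1}(X_{j-1},\cdot)$, and set
\begin{equation}\label{E:chain}
Y_j:=y_{n-j}(X_j),\qquad0\le j\le n/2.
\end{equation}
This process satisfies (i) and (ii), with $C_1$ independent of $n$ and $z$. To see (ii), note that $\fh_{n-j,\zeta}(X_j)/\fh_{n-j}(X_j)$ is a martingale by \eqref{E:exact}. Differentiating at $\zeta=\lambda$, we find that so is
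\[
N_j:=-X_j-S_{n-j}'(\lambda)-\partial_\zeta\log H_{n-j,\zeta}(X_j)\big|_{\zeta=\lambda}+S_n'(\lambda)-m_n.
\]
The derivative of $\log H$ is bounded by Cauchy's estimate, and $S_k'(\lambda)-m_k$ is a constant multiple of $\log k$. Hence $N_j-Y_j$ is bounded for $j\le n/2$.

\section{Tail of DG extrema}\label{S:tail}

\subsection{Preliminaries}
A \emph{solution} is a sequence of measurable functions $U_k\colon\R\to[0,1]$, $k\ge T$, obeying \eqref{E:rec}. The order between two solutions at time $T$ persists at later times. Define $w_k$ by
\begin{equation}\label{E:w}
U_k=b^k\fh_kw_k=k^{3/2}e^{-\lambda y_k}H_kw_k,
\end{equation}
where the second equality uses \eqref{E:lambda} and \eqref{E:mn}. We call a solution \emph{admissible} if $w_T$ is bounded and $\int|z|w_T(z)\,\dd z<\infty$.

Every $U^f$ with $f\in\FF$ is admissible. Indeed, a union bound and the exponential Chebyshev inequality give $U_T^f(z)\le C\min\{1,e^{2\lambda z}\}$. Everything below remains valid if solutions start at a later time than $T$, with the same functions $\fh_k$ and $\fl_k$.

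Put $\chi_k:=\Phi(U_k)/(bU_k)$, with $\chi_k:=1$ where $U_k=0$. Then $0\le1-\chi_k\le\min\{1,bU_k\}$, and \eqref{E:rec} becomes
\begin{equation}\label{E:wrec}
w_{k+1}=\sP_{k+1}(\chi_kw_k).
\end{equation}
In particular, $\|w_k\|_\infty$ is non-increasing. From \eqref{E:w} and $U_k\le1$ we get the two bounds that confine the nonlinearity to a logarithmic window:
\begin{equation}\label{E:window}
w_k\le Ck^{-3/2}e^{\lambda y_k},\qquad1-\chi_k\le Ck^{3/2}e^{-\lambda y_k}w_k.
\end{equation}

Introduce the measures $\mu_k(\dd z):=w_k\pi_k\,\dd z$ and $\rho_k:=(1-\chi_k)\mu_k$, with total masses $|\mu_k|$ and $|\rho_k|$. For small real $\xi$ let $E_{k,\xi}:=\fl_{k,\lambda+\ii\xi}/\fl_k$. By \eqref{E:exact} and \eqref{E:wrec},
\begin{equation}\label{E:conserv}
\int E_{k+1,\xi}\,\dd\mu_{k+1}=\int E_{k,\xi}\,\dd\mu_k-\int E_{k,\xi}\,\dd\rho_k.
\end{equation}
Taking $\xi=0$ gives $|\mu_{k+1}|=|\mu_k|-|\rho_k|$. Lemma~\ref{L:exact} and Taylor's formula give, uniformly in $z$,
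\begin{equation}\label{E:E}
E_{k,\xi}(z)=\exp\Bigl\{\ii\xi y_k(z)+\tfrac12\varsigma^2\xi^2k+O\bigl(|\xi|\log k+|\xi|^3k\bigr)\Bigr\}.
\end{equation}
So the real function $\hat y_k:=-\ii\,\partial_\xi E_{k,\xi}|_{\xi=0}$ equals $y_k+O(\log k)$. For an admissible solution each $\mu_k$ has a finite first moment, and differentiating \eqref{E:conserv} yields
\begin{equation}\label{E:Mk}
M_{k+1}=M_k-\int\hat y_k\,\dd\rho_k,\qquad\text{where}\quad M_k:=\int\hat y_k\,\dd\mu_k.
\end{equation}

\subsection{Key proposition}
The constant in Theorem~\ref{T:tail} is a multiple of the limit of $M_k$.

\begin{proposition}\label{P:M}
For an admissible solution, $|\mu_k|=O(k^{-1/2})$ and $\|w_k\|_\infty=O(1/k)$. The limit
\[
M:=\lim_{k\to\infty}M_k=\lim_{k\to\infty}\int y_k^+\,\dd\mu_k
\]
exists and is finite, and
\[
\Sigma_k:=\sum_{j\ge k}\int(|y_j|+\log j)\,\dd\rho_j\underset{k\to\infty}\longrightarrow0.
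\]
Furthermore:
\begin{enumerate}
\item $M$ is monotone in the solution, and replacing $U_k$ by $U_k(\cdot+1)$ multiplies it by $e^\lambda$.
\item $M>0$ if $\inf_{[0,1]}U_T>0$.
\item If solutions $U^{(i)}$ are dominated by one admissible solution and $U^{(i)}_T\to0$ pointwise, then $M^{(i)}\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof $C$ depends on the solution only through an upper bound on $\|w_T\|_\infty+|\mu_T|$.

\emph{Step 1: consequences of \eqref{E:window}.} The density of $\rho_k$ is at most $Ck^{3/2}e^{-\lambda|y_k|}$. Splitting at $|y_k|=5\lambda^{-1}\log k$ gives
\begin{equation}\label{E:loss}
\int(|y_k|+\log k)\,\dd\rho_k\le C|\rho_k|\log k+Ck^{-3}.
\end{equation}
Summation by parts then gives
\begin{equation}\label{E:Sigma}
\Sigma_k\le C\Bigl(|\mu_k|\log k+\sum_{j>k}\frac{|\mu_j|}j+k^{-2}\Bigr).
\end{equation}
The first bound in \eqref{E:window} also shows $\int_{y_k\le0}(1+|y_k|)\,\dd\mu_k\le Ck^{-3/2}$, whence
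\begin{equation}\label{E:plus}
\Bigl|\int y_k^+\,\dd\mu_k-M_k\Bigr|\le C|\mu_k|\log k+Ck^{-3/2}.
\end{equation}
Since $\sum_j|\rho_j|\le|\mu_T|$, formulas \eqref{E:Mk}, \eqref{E:loss} and \eqref{E:plus} imply
\begin{equation}\label{E:crude}
\int y_k^+\,\dd\mu_k\le|M_T|+C\log k.
\end{equation}

\emph{Step 2: decay of the mass.} We use an argument of Nash type. By \eqref{E:wrec} and Lemma~\ref{L:llt},
\begin{equation}\label{E:sup}
\|w_{2k}\|_\infty\le C|\mu_k|/\sqrt k.
\end{equation}
Split $\mu_{2k}$ over the regions $y_{2k}\le0$, $0<y_{2k}\le a\sqrt k$ and $y_{2k}>a\sqrt k$. The middle region has mass at most $Ca|\mu_k|$, and we fix $a$ so that $Ca=1/4$. Markov's inequality in the last region gives
\begin{equation}\label{E:nash}
|\mu_{2k}|\le\frac14|\mu_k|+\frac C{\sqrt k}\Bigl(1+\int y_{2k}^+\,\dd\mu_{2k}\Bigr).
\end{equation}
Insert \eqref{E:crude}, iterate along $k=2^jT$, and use that $|\mu_k|$ is non-increasing. The result is
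\[
|\mu_k|\le C\min\bigl\{1,(|M_T|+\log k)/\sqrt k\bigr\}.
\]
By \eqref{E:Sigma}, $\Sigma_k\to0$ and $\Sigma_T\le C\log(2+|M_T|)$. So $M_k$ converges, and
\begin{equation}\label{E:MM}
|M-M_k|\le C\Sigma_k,\qquad|M-M_T|\le C\log(2+|M_T|).
\end{equation}
By \eqref{E:plus}, $\int y_k^+\,\dd\mu_k\to M$. This sequence is thus bounded, and a second use of \eqref{E:nash} gives $|\mu_k|=O(k^{-1/2})$. Then \eqref{E:sup} gives $\|w_k\|_\infty=O(1/k)$.

\emph{Step 3: the three properties.} Monotonicity is clear from $M=\lim\int y_k^+\,\dd\mu_k$. The shift replaces $w_k$ by $e^\lambda w_k(\cdot+1)$. Since $\pi_k$ is periodic and $|\mu_k|\to0$, we get (1).

For (2), take a large integer $R$ and consider the solution $\tilde U$ with $\tilde w_T=1_{[-R,1-R]}$. It satisfies $\tilde U_T\le Ce^{-\lambda R}$, so it does take values in $[0,1]$. The constants above do not depend on $R$, and $\tilde M_T$ is positive and of exact order $R$. By \eqref{E:MM}, $\tilde M\ge cR-C\log R>0$ for large $R$. Also $\tilde U_T\le U_T(\cdot+R)$ for large $R$. By (1), $M\ge e^{-\lambda R}\tilde M>0$.

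For (3), \eqref{E:Sigma} shows that $\Sigma_k^{(i)}\to0$ as $k\to\infty$, uniformly in $i$. For fixed $k$, $M_k^{(i)}\to0$ by dominated convergence. Now use \eqref{E:MM}.
\end{proof}

\subsection{Proof of the tail asymptotics}
Fix an admissible solution, on which constants may now depend. We use the chain \eqref{E:chain} and the time $\tau$ of Lemma~\ref{L:ballot}.

\begin{lemma}\label{L:stop}
For all $n\ge T$ we have $w_n\le Cn^{-3/2}(1+y_n^+)$. If $n\ge2T$, $1\le\ell\le n/2$ and $y_n(z)\ge0$, then
\begin{equation}\label{E:stop}
\bigl|w_n(z)-E\bigl(w_{n-\ell}(X_\ell);\tau>\ell\bigr)\bigr|\le Cn^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{E:wrec} and optional stopping,
\[
w_n(z)=E\bigl(w_{n-\tau\wedge\ell}(X_{\tau\wedge\ell})\bigr)-E\sum_{j=1}^{\tau\wedge\ell}\bigl[(1-\chi_{n-j})w_{n-j}\bigr](X_j).
\]
On $\{\tau\le\ell\}$ we have $w_{n-\tau}(X_\tau)\le Cn^{-3/2}$ by \eqref{E:window}. Take $\ell=\lfloor n/2\rfloor$, drop the sum, and use $\|w_{n-\ell}\|_\infty\le C/n$ with Lemma~\ref{L:ballot}(3). This proves the first claim when $y_n(z)\ge0$ and $n\ge2T$. The other cases follow from \eqref{E:window} and the boundedness of $w_n$.

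By the first claim and \eqref{E:window}, a term of the sum with $j<\tau$ is at most $Cn^{-3/2}(1+Y_j)^2e^{-\lambda Y_j}$. The term $j=\tau$ is at most $Cn^{-3/2}$. Lemma~\ref{L:ballot}(2) now gives \eqref{E:stop}.
\end{proof}

\begin{lemma}\label{L:profile}
Let $c_\star:=\sqrt{2/\pi}\,\varsigma^{-3}$ and $\Psi(t):=c_\star M\,t^+e^{-t^2/(2\varsigma^2)}$. Then
\[
\sup_{z\in\R}\bigl|nw_n(z)-\Psi\bigl(y_n(z)/\sqrt n\bigr)\bigr|\underset{n\to\infty}\longrightarrow0.
\]
\end{lemma}

\begin{proof}
\emph{Weak convergence.} Let $\bar\mu_n$ be the image of $\sqrt n\,\mu_n$ under $z\mapsto y_n(z)/\sqrt n$. By Proposition~\ref{P:M} and \eqref{E:window}, these measures have bounded masses, densities and first absolute moments, and $\bar\mu_n((-\infty,0])\to0$.

Fix $\xi\in\R$ and put $\xi_n:=\xi/\sqrt n$. For $n$ large and $T\le j\le n$, \eqref{E:E} gives $\sqrt n\,|\operatorname{Im}E_{j,\xi_n}|\le C_\xi(|y_j|+\log j)$. Hence, by \eqref{E:conserv},
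\[
\sqrt n\,\Bigl|\operatorname{Im}\int E_{n,\xi_n}\,\dd\mu_n-\operatorname{Im}\int E_{k,\xi_n}\,\dd\mu_k\Bigr|\le C_\xi\Sigma_k.
\]
For fixed $k$ we have $\sqrt n\operatorname{Im}\int E_{k,\xi_n}\,\dd\mu_k\to\xi M_k$. Let $n\to\infty$ and then $k\to\infty$, and use \eqref{E:E} at time $n$. We obtain
\[
\int\sin(\xi t)\,\bar\mu_n(\dd t)\longrightarrow M\xi e^{-\varsigma^2\xi^2/2}=\int\sin(\xi t)\Psi(t)\,\dd t.
\]
A finite measure on $(0,\infty)$ is determined by its sine transform. So $\bar\mu_n\to\Psi(t)\,\dd t$ weakly.

\emph{Local convergence.} Fix $\delta\in(0,1/2]$ and let $\ell:=\lfloor\delta n\rfloor$ and $k:=n-\ell$. By Lemma~\ref{L:llt}, uniformly in $z$,
\[
n\,\sP_{n,k}w_k(z)=\frac n{\sqrt{k\ell}}\int\mathfrak n\Bigl(\frac{\sqrt k\,t-y_n(z)}{\sqrt\ell}\Bigr)\bar\mu_k(\dd t)+o(1)=\Psi_\delta\bigl(y_n(z)/\sqrt n\bigr)+o(1),
\]
where
\[
\Psi_\delta(t_0):=\frac1{\sqrt{\delta(1-\delta)}}\int\mathfrak n\Bigl(\frac{\sqrt{1-\delta}\,t-t_0}{\sqrt\delta}\Bigr)\Psi(t)\,\dd t.
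\]
The uniformity holds because the integrands are uniformly bounded and uniformly Lipschitz. Note that $\Psi_\delta\to\Psi$ uniformly as $\delta\downarrow0$.

Iterating \eqref{E:wrec} and using $\|w_k\|_\infty\le C/n$,
\[
0\le n\bigl[\sP_{n,k}w_k(z)-w_n(z)\bigr]\le C\,E\Bigl(1-\prod_{j=1}^\ell\chi_{n-j}(X_j)\Bigr).
\]
Let $\varepsilon>0$ and $y_n(z)\ge\varepsilon\sqrt n$. For $n$ large, Doob's inequality shows that $\min_{j\le\ell}Y_j\le\varepsilon\sqrt n/2$ has probability at most $C\delta/\varepsilon^2$. Off this event the product tends to one uniformly, by \eqref{E:window}. Letting $n\to\infty$ and then $\delta\downarrow0$ proves uniform convergence on $\{y_n\ge\varepsilon\sqrt n\}$. On the complement, both $nw_n$ and $\Psi(y_n/\sqrt n)$ are at most $C\varepsilon+o(1)$, by Lemma~\ref{L:stop}. Let $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:tail}]
Consider the solution $U^f$, with limit $M^f$. Let $y:=y_n(z)\in[0,R]$, and let $\delta,\ell,k$ be as in the previous proof. By \eqref{E:stop}, Lemma~\ref{L:profile} and Lemma~\ref{L:ballot}(3),
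\[
\Bigl|n^{3/2}w_n(z)-c_\star M^f(n/k)^{3/2}E\bigl(Y_\ell\,e^{-Y_\ell^2/(2\varsigma^2k)};\tau>\ell\bigr)\Bigr|\le C+o(1),
\]
with $C$ independent of $R$ and $\delta$. Since $1-e^{-t^2}\le|t|$, Lemma~\ref{L:ballot}(4) shows that removing the exponential changes the expectation by at most $C(1+R)\sqrt\delta+o(1)$. What remains is within $C$ of $y$, by Lemma~\ref{L:ballot}(1). Letting $n\to\infty$ and then $\delta\downarrow0$, we get
\[
\limsup_{n\to\infty}\sup_{0\le y_n(z)\le R}\bigl|n^{3/2}w_n(z)-c_\star M^fy_n(z)\bigr|\le C,
\]
with $C$ independent of $R$.

To pass to $F_n^f=\Phi(U_{n-1}^f)$, use \eqref{E:w}, $H_n\to h$ and $y_{n-1}=y_n+v+o(1)$. We have $\Phi(t)=bt+O(t^2)$, and $U_n^2\le Ce^{-\lambda y_n}$ for $y_n\ge0$ by Lemma~\ref{L:stop}. The asymptotics follow with
\begin{equation}\label{E:Cf}
\CC(f):=be^{-\lambda v}c_\star M^f.
\end{equation}
The last two assertions follow from Proposition~\ref{P:M}(1,2). Indeed, $U_k^{f(\cdot+1)}=U_k^f(\cdot+1)$, and \eqref{E:gauss} gives $\inf_{[0,1]}U_T^f>0$ unless $f$ vanishes identically.
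\end{proof}

\section{Limit law}\label{S:limit}

\subsection{The derivative martingale}
Let $\mathbf P_z$ be the law of the chain on the infinite tree that has $\varphi_\varrho=z$ and uses the kernel $Q_\infty$ on every edge. Put $\mathbf P:=\int Q_\infty(0,z)\mathbf P_z\,\dd z$. For $x\in\Lambda_\ell$ write $V_x:=v\ell-\varphi_x$, and define
\[
W_\ell:=\sum_{x\in\Lambda_\ell}h(\varphi_x)e^{-\lambda V_x},\qquad D_\ell:=\sum_{x\in\Lambda_\ell}V_x\,h(\varphi_x)e^{-\lambda V_x}.
\]
The next lemma uses the standard truncation argument; see Biggins and Kyprianou~\cite{BK}.

\begin{lemma}\label{L:deriv}
For every $z$, $\mathbf P_z$-almost surely, $W_\ell\to0$, $\min_{x\in\Lambda_\ell}V_x\to\infty$, and $D_\ell$ converges to a limit $Z_\varrho\in[0,\infty)$.
\end{lemma}

\begin{proof}
Let $X_j$ be the Markov chain started at $z$ with transition density
\[
e^{\lambda(z'-z)-\psi(\lambda)}\frac{h(z')}{h(z)}Q_\infty(z,z').
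\]
By \eqref{E:lambda}, for any integrable path functional $\Xi$,
\begin{equation}\label{E:m21}
\mathbf E_z\sum_{x\in\Lambda_\ell}h(\varphi_x)e^{-\lambda V_x}\,\Xi(\text{values on the path from $\varrho$ to $x$})=h(z)e^{\lambda z}E\,\Xi(X_0,\dots,X_\ell).
\end{equation}
For $R\ge z$, the process $Y_j:=R+vj-X_j$ satisfies the assumptions of Lemma~\ref{L:ballot}. The martingale is $N_j:=Y_j-\dot h(X_j)$, where $\dot h:=\partial_\zeta\log h_\zeta|_{\zeta=\lambda}$.

The process $W_\ell$ is a non-negative martingale, so it converges and is a.s.\ bounded. Thus the events $\Omega_R:=\{\inf_xV_x\ge-R\}$ increase to an event of full probability. By \eqref{E:m21}, $\mathbf E_z(W_\ell;\Omega_R)\le h(z)e^{\lambda z}P(\tau>\ell)\to0$. Hence $W_\ell\to0$, which forces $\min_{\Lambda_\ell}V_x\to\infty$.

Now sum $[R+V_x-\dot h(\varphi_x)]h(\varphi_x)e^{-\lambda V_x}$ over the vertices obtained by stopping each ray at generation $\ell$ or at its first vertex with $V_x<-R$, whichever comes first. This is a martingale in $\ell$. By \eqref{E:m21} and Lemma~\ref{L:ballot}(1), its $L^1$-norm is at most $h(z)e^{\lambda z}E|N_{\tau\wedge\ell}|$, which is bounded in $\ell$. So it converges a.s. On $\Omega_R$ it equals $D_\ell+O(W_\ell)$. The limit is non-negative because eventually all $V_x$ in generation $\ell$ are positive.
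\end{proof}

For a vertex $x$, let $Z_x$ be the limit of the part of $D_\ell$ that comes from the descendants of $x$. It exists by the lemma applied to the subtree of $x$, and it is the sum of $Z_{x'}$ over the children $x'$ of $x$. We use shift invariance and $W_\ell\to0$ to identify its law. Given the first $\ell$ generations, the variables $Z_x$, $x\in\Lambda_\ell$, are independent, and
\begin{equation}\label{E:scale}
e^{\lambda(v\ell-\lfloor\varphi_x\rfloor)}Z_x\ \text{ has the law of $Z_\varrho$ under }\mathbf P_{\varphi_x-\lfloor\varphi_x\rfloor}.
\end{equation}

We now follow the conditioning argument of Lalley and Sellke~\cite{LS}.

\begin{proposition}\label{P:laplace}
Let $j\ge0$ and let $f_x\in\FF$ for $x\in\Lambda_j$. For a vertex $x$ in a later generation, let $f_x$ be the function assigned to its ancestor in $\Lambda_j$. As $n\to\infty$ along an $s$-sequence, for every $z$,
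\[
\mathbb E_n^0\Bigl(\exp\Bigl\{-\sum_{x\in\Lambda_n}f_x(\varphi_x-\lfloor m_n\rfloor)\Bigr\}\,\Big|\,\varphi_\varrho=z\Bigr)\longrightarrow\mathbf E_z\exp\Bigl\{-e^{\lambda s}\sum_{x\in\Lambda_j}\CC(f_x)Z_x\Bigr\}.
\]
The same holds without the conditioning if $\mathbf E_z$ is replaced by $\mathbf E$.
\end{proposition}

\begin{proof}
Fix $\ell\ge j$. Conditioning on generation $\ell$ turns the left side into the expectation of
\[
\prod_{x\in\Lambda_\ell}\bigl[1-F_{n-\ell}^{f_x}(\varphi_x-\lfloor m_n\rfloor)\bigr].
\]
By Theorem~\ref{T:flow}, the law of the first $\ell$ generations converges in total variation to their law under $\mathbf P_z$. Also $y_{n-\ell}(\varphi_x-\lfloor m_n\rfloor)\to V_x-s$. On $\{\min_{\Lambda_\ell}V_x\ge2\}$, Theorem~\ref{T:tail} therefore places every limit point of $F_{n-\ell}^{f_x}(\varphi_x-\lfloor m_n\rfloor)$ between the two numbers
\[
e^{\lambda s}h(\varphi_x)e^{-\lambda V_x}\bigl[\CC(f_x)V_x\pm C\bigr],
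\]
with $C$ independent of $\ell$.

Let $\ell\to\infty$. By Lemma~\ref{L:deriv}, the above event eventually occurs, and the largest of these numbers in absolute value tends to zero. For either sign, their sum over $x\in\Lambda_\ell$ tends to $e^{\lambda s}\sum_{x\in\Lambda_j}\CC(f_x)Z_x$, and the sum of their absolute values stays bounded. Fatou's lemma in $n$ and bounded convergence in $\ell$ give the claim. The unconditioned version follows because $Q_n(0,\cdot)\to Q_\infty(0,\cdot)$ in total variation.
\end{proof}

\begin{lemma}\label{L:Z}
$\mathbf P$-almost surely, $Z_x>0$ for all $x$, and $\max_{x\in\Lambda_\ell}Z_x\to0$.
\end{lemma}

\begin{proof}
Fix an $s$-sequence for some $s$, and let $f:=\infty1_{[0,\infty)}$ and $t_i:=\CC(f)e^{\lambda(s-i)}$. Apply Proposition~\ref{P:laplace} with $j=0$ to $f(\cdot-i)$. Its left side is $1-F_n^f(z-i-\lfloor m_n\rfloor)$, to which Theorem~\ref{T:tail} applies directly. Comparing the two gives
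\begin{equation}\label{E:LZ}
\mathbf E_z\bigl(1-e^{-t_iZ_\varrho}\bigr)=t_i\,h(z)e^{\lambda z}\,[\,i+O(1)\,],
\end{equation}
uniformly in $z\in[0,1]$ and integers $i\ge3$. Hence the $1$-periodic function $q(z):=\mathbf P_z(Z_\varrho=0)$ is less than one everywhere. By \eqref{E:scale} it satisfies $q=(Q_\infty q)^b$. So \eqref{E:gauss} gives $\sup q<1$, and then $\sup q\le(\sup q)^b$ gives $q=0$. This proves positivity.

The function $\phi(t):=e^\lambda(1-e^{-e^{-\lambda}t})-(1-e^{-t})$ vanishes at zero and is strictly increasing on $[0,\infty)$. Using \eqref{E:LZ} at $i+1$ and at $i$, we get $\mathbf E_z\phi(t_iZ_\varrho)\le Ct_i$. Therefore $\mathbf P_z(Z_\varrho>t)\le C/t$ for all $t>0$ and $z\in[0,1]$. By \eqref{E:scale}, the conditional probability of $\max_{\Lambda_\ell}Z_x>\varepsilon$ given the first $\ell$ generations is at most $CW_\ell/\varepsilon$. This tends to zero, and the maximum is non-increasing in $\ell$.
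\end{proof}

The consistent family $\{Z_x\}$ defines, under $\mathbf P$, a finite measure on $\{0,\dots,b-1\}^{\mathbb N}$. Let $Z_\beta$ be its image under $x\mapsto\sum_ix_ib^{-i}$. By Lemma~\ref{L:Z}, $Z_\beta$ has no atoms and charges every non-empty open set. It gives mass $Z_x$ to the interval $I_x:=[x]_\ell+[0,b^{-\ell}]$ for each $x\in\Lambda_\ell$.

\subsection{The cluster law}
Write $\langle\omega,f\rangle:=\int f\,\dd\omega$.

\begin{lemma}\label{L:cluster}
There are $\tilde c_\beta\in(0,\infty)$ and a law $\nu_\beta$ on locally finite point measures on $\Z$, concentrated on $\{\max\omega=0,\ \omega(\Z)=\infty\}$, such that
\begin{equation}\label{E:Crep}
\CC(f)=\tilde c_\beta\sum_{r\in\Z}e^{-\lambda r}\int\bigl(1-e^{-\langle\omega,f(r+\cdot)\rangle}\bigr)\nu_\beta(\dd\omega),\qquad f\in\FF.
\end{equation}
\end{lemma}

\begin{proof}
Define measures on the space of point measures by
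\[
\Gamma_k(\cdot):=be^{-\lambda v}c_\star\int y_k(z)^+\,b^{-k}\fl_k(z)\,\mathbb P_k^z\Bigl(\sum_{x\in\Lambda_k}\delta_{\varphi_x}\in\cdot\Bigr)\dd z.
\]
Since $w_k\pi_k=b^{-k}\fl_kU_k$, Proposition~\ref{P:M} and \eqref{E:Cf} give
\[
\CC(f)=\lim_{k\to\infty}\int\bigl(1-e^{-\langle\omega,f\rangle}\bigr)\Gamma_k(\dd\omega).
\]
In particular, $\Gamma_k(\max\omega\ge r)\to e^{-\lambda r}\CC(\infty1_{[0,\infty)})$. Let $\Gamma_k^r$ be the restriction of $\Gamma_k$ to $\{\max\omega=r\}$. Its mass tends to $\tilde c_\beta e^{-\lambda r}$, where
\[
\tilde c_\beta:=(1-e^{-\lambda})\,\CC(\infty1_{[0,\infty)})>0.
\]
More generally, for $f\in\FF$,
\begin{equation}\label{E:Gr}
\int e^{-\langle\omega,f\rangle}\,\Gamma_k^r(\dd\omega)\longrightarrow\CC(f+\infty1_{[r,\infty)})-\CC(f+\infty1_{(r,\infty)}).
\end{equation}

By Proposition~\ref{P:M}(3), $\CC(\varepsilon1_{[-R,0]})\to0$ as $\varepsilon\downarrow0$, for each $R$. Also
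\[
\limsup_{k\to\infty}\Gamma_k^0\bigl(\omega([-R,0])>1/\varepsilon\bigr)\le(1-e^{-1})^{-1}\CC(\varepsilon1_{[-R,0]}).
\]
So $\{\Gamma_k^0\}$ is tight. By \eqref{E:Gr} it converges weakly to $\tilde c_\beta\nu_\beta$ for a probability measure $\nu_\beta$, which is carried by the closed set $\{\max\omega=0\}$. On that set, $e^{-\langle\omega,f\rangle}$ depends on finitely many coordinates and is continuous. The shift rule for $\CC$ then identifies the limit in \eqref{E:Gr} as
\[
\tilde c_\beta\,e^{-\lambda r}\int e^{-\langle\omega,f(r+\cdot)\rangle}\,\nu_\beta(\dd\omega).
\]
We get \eqref{E:Crep} by summing over $r$. Only $r$ bounded from below contribute, and the contribution of large $r$ is controlled by the limit of $\Gamma_k(\max\omega\ge r)$.

It remains to show that the clusters are infinite. Fix $N\ge T$. For $k\ge N$, let $U_k^{(R)}(z)$ be the $\mathbb P_k^z$-probability that some vertex of $\Lambda_{k-N}$ has, among its descendants in $\Lambda_k$, one with value at least $0$ and one with value below $-R$. This is a solution starting at time $N$. It is dominated by $U^f$ for $f=\infty1_{[0,\infty)}$, and $U_N^{(R)}\to0$ pointwise as $R\to\infty$. If $\max\omega=0$ and $\omega([-R,0])<b^N$, then the event defining $U_k^{(R)}$ occurs. Hence, by Proposition~\ref{P:M}(3),
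\[
\tilde c_\beta\,\nu_\beta\bigl(\omega([-R,0])<b^N\bigr)\le be^{-\lambda v}c_\star M^{(R)}\underset{R\to\infty}\longrightarrow0.
\]
So $\omega(\Z)\ge b^N$ almost surely, for every $N$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{T:max}]
Apply Proposition~\ref{P:laplace} with $j=0$ and $f=\infty1_{(r,\infty)}$. By \eqref{E:Crep}, $\CC(f)=\tilde c_\beta e^{-\lambda r}/(e^\lambda-1)$. This gives the limit with $\mathcal Z_\beta:=Z_\varrho=Z_\beta([0,1])$, which lies in $(0,\infty)$ by Lemmas~\ref{L:deriv} and~\ref{L:Z}. The limit is thus a proper distribution function. Tightness follows because every sequence tending to infinity has a subsequence that is an $s$-sequence for some $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:proc}]
Let $f\colon[0,1]\times\Z\to[0,\infty)$ be continuous with compact support. For $x\in\Lambda_j$, let $f_x^+(r)$ and $f_x^-(r)$ be the maximum and the minimum of $f(\cdot,r)$ on $I_x$. By Proposition~\ref{P:laplace}, every limit point of $E_{n,\beta}\,e^{-\int f\dd\eta_n}$ along an $s$-sequence lies between the two numbers
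\[
\mathbf E\exp\Bigl\{-e^{\lambda s}\sum_{x\in\Lambda_j}\CC(f_x^\pm)Z_\beta(I_x)\Bigr\}.
\]
By \eqref{E:Crep} and dominated convergence, both tend as $j\to\infty$ to
\[
\mathbf E\exp\Bigl\{-\tilde c_\beta e^{\lambda s}\int Z_\beta(\dd t)\sum_{r\in\Z}e^{-\lambda r}\int\nu_\beta(\dd\omega)\bigl(1-e^{-\langle\omega,f(t,r+\cdot)\rangle}\bigr)\Bigr\}.
\]
This is the Laplace functional of the process in the statement. That process is locally finite, because only finitely many $r_i$ exceed any given level and each $\omega_i$ is locally finite with $\max\omega_i=0$. Convergence of Laplace functionals therefore gives convergence in law. The stated properties of $Z_\beta$ and $\nu_\beta$ were proved in Lemmas~\ref{L:Z} and~\ref{L:cluster}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aid} E.~A\"id\'ekon. Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} 41 (2013).

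\bibitem{BR} G.~Benfatto and J.~Renn. Nontrivial fixed points and screening in the hierarchical two-dimensional Coulomb gas. \emph{J. Stat. Phys.} 67 (1992).

\bibitem{BeLu} Z.~Benzaid and D.~A. Lutz. Asymptotic representation of solutions of perturbed systems of linear difference equations. \emph{Stud. Appl. Math.} 77 (1987).

\bibitem{BK} J.~D. Biggins and A.~E. Kyprianou. Measure change in multitype branching. \emph{Adv. Appl. Probab.} 36 (2004).

\bibitem{BH1} M.~Biskup and H.~Huang. A limit law for the maximum of subcritical DG model on a hierarchical lattice. arXiv:2309.09389 (numbering as in the 2026 version).

\bibitem{BH2} M.~Biskup and H.~Huang. Phase transition and critical behavior in hierarchical integer-valued Gaussian and Coulomb gas models. arXiv:2412.08964.

\bibitem{BL} M.~Biskup and O.~Louidor. A limit law for the most favorite point of simple random walk on a regular tree. arXiv:2111.09513.

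\bibitem{Bra} M.~Bramson. Convergence of solutions of the Kolmogorov equation to travelling waves. \emph{Mem. Amer. Math. Soc.} 44 (1983).

\bibitem{BDZ} M.~Bramson, J.~Ding and O.~Zeitouni. Convergence in law of the maximum of nonlattice branching random walk. arXiv:1404.3423.

\bibitem{Efr} B.~Efron. Increasing properties of P\'olya frequency functions. \emph{Ann. Math. Statist.} 36 (1965).

\bibitem{HM} M.~Hairer and J.~C. Mattingly. Yet another look at Harris' ergodic theorem for Markov chains. In \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}. Birkh\"auser, 2011.

\bibitem{HNRR} F.~Hamel, J.~Nolen, J.-M. Roquejoffre and L.~Ryzhik. The logarithmic delay of KPP fronts in a periodic medium. \emph{J. Eur. Math. Soc.} 18 (2016).

\bibitem{Kato} T.~Kato. \emph{Perturbation Theory for Linear Operators}. Second edition, Springer, 1976.

\bibitem{LS} S.~P. Lalley and T.~Sellke. A conditional limit theorem for the frontier of a branching Brownian motion. \emph{Ann. Probab.} 15 (1987).

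\bibitem{LRSY} Y.~Liang, Y.-X. Ren, Q.~Shi and F.~Yang. From multitype branching Brownian motions to branching Markov additive processes. arXiv:2512.21159.

\bibitem{LTZ} E.~Lubetzky, C.~Thornett and O.~Zeitouni. Maximum of branching Brownian motion in a periodic environment. arXiv:1812.04189.

\bibitem{Mad} T.~Madaule. Convergence in law for the branching random walk seen from its tip. \emph{J. Theoret. Probab.} 30 (2017).

\bibitem{MP} D.~H.~U. Marchetti and J.~F. Perez. The Kosterlitz--Thouless phase transition in two-dimensional hierarchical Coulomb gases. \emph{J. Stat. Phys.} 55 (1989).

\bibitem{NRR} J.~Nolen, J.-M. Roquejoffre and L.~Ryzhik. Convergence to a single wave in the Fisher-KPP equation. \emph{Chinese Ann. Math. Ser. B} 38 (2017).

\end{thebibliography}

\end{document}
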